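\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title[Breather solutions in random media]{Construction of breather solutions for nonlinear Klein-Gordon equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct small-amplitude breathers for a nonlinear Klein-Gordon equation on the real line with a random potential of Anderson type. The potential may be smooth and arbitrarily close to a constant, and the nonlinearity need not be odd. Almost surely, breathers bifurcate from every eigenfunction of the linear problem. If the random couplings have a positive density, breathers exist for almost every frequency in the spectrum. The proof is based on spatial dynamics. Its main obstacle is that the hyperbolicity produced by the disorder degenerates along the harmonics.
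\end{abstract}

\maketitle

\section{Introduction}

In one space dimension, an arbitrarily weak random potential traps linear waves. The Schr\"odinger operator has dense pure point spectrum \cite{KS,DSS}, and each eigenfunction gives a time-periodic, spatially localized solution of the linear wave equation. Whether such solutions survive a nonlinearity has been studied since the work of Fr\"ohlich, Spencer and Wayne \cite{FSW}. On lattices, Albanese and Fr\"ohlich \cite{AF88,AF91} constructed Cantor families of time-periodic solutions. Quasi-periodic solutions of discrete random Schr\"odinger equations were found by Bourgain and Wang \cite{BW} at large disorder, and by Liu and Wang \cite{LW} at arbitrary disorder in dimension one. Shi and Wang \cite{SW} treated a lattice wave equation with a quasi-periodic potential. On a lattice the linear operator is bounded, so only finitely many multiples of a frequency meet its spectrum. On the line infinitely many do, and the localization length grows without bound along them. We know of no earlier persistence result for a random wave equation on the line.

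In the continuum, time-periodic localized solutions, or breathers, are exceptional. Those of the sine-Gordon equation are destroyed by perturbations of the nonlinearity \cite{De}. Bound states of a decaying potential typically lose their energy through higher harmonics, see \cite{SoW} and the recent one-dimensional result \cite{CDKP}. Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS} prevented this loss by periodic step coefficients whose spectral gaps contain the odd harmonics. Maier \cite{M} showed that a necklace graph with suitable edge lengths has such gaps, and obtained breathers from a center manifold reduction of the period maps. Variational methods give large breathers in periodic media and graphs \cite{HR,MRS} and in locally perturbed periodic media \cite{HOR}. All these constructions keep the higher harmonics out of the spectrum. They use odd nonlinearities and specially chosen coefficients of low regularity, and the frequency is tied to the period of the medium.

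This article settles the one-dimensional continuum counterpart of the problem treated in \cite{AF91}. We start from the mechanism of \cite{M} and let disorder take the place of the gaps.

\subsection{Statement of the problem}

We study the equation
\begin{equation}\label{kg}
\partial_t^2u=\partial_x^2u-V(x)u-f(u),\qquad V(x)=\mu+\sum_{n\in\Z}q_nv(x-n),\qquad t,x\in\R,
\end{equation}
with $\mu>0$, under the following assumptions.
\begin{itemize}
\item[(A1)] The couplings $q_n\in[0,1]$ are independent and have a common bounded density $\rho$.
\item[(A2)] The function $v\ge0$ is bounded and supported in $[0,1]$. With $\hat v(\xi)=\int v(x)e^{-i\xi x}dx$, there is $\alpha\in(0,1)$ such that $\{\xi>0:|\hat v(\xi)|<e^{-\xi^\alpha}\}$ has finite measure.
\item[(A3)] The function $f$ is real analytic near $0$, and $f(u)=\sigma u^3+O(u^4)$ with $\sigma=\pm1$.
\end{itemize}
The operator $H=-\partial_x^2+V$ almost surely has pure point spectrum, cf.\ Theorem \ref{loc}. Its eigenvalues are simple and larger than $\mu$.

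By a \emph{breather of frequency $\omega$} we mean a real solution of \eqref{kg} which is even in $t$, has minimal period $2\pi/\omega$, and for which $x^j\partial_t^l\partial_x^iu$ is bounded for all $j,l\ge0$ and $i\le2$. In particular it has finite energy.

\subsection{The main theorems}

\begin{thm}\label{main}
Assume {\rm(A1)--(A3)}. Almost surely, the following holds for every eigenvalue $E$ of $H$ with real normalized eigenfunction $\phi$. There are a constant $C$ and a measurable set $\mathcal C\subset(0,1)$ with
\[
\lim_{\delta\to0}\delta^{-1}|\mathcal C\cap(0,\delta)|=1
\]
such that, for each $\xi\in\mathcal C$, equation \eqref{kg} has a breather $u$ of frequency $\omega=\sqrt{E+\sigma\xi}$ with
\[
\sup_{t,x}\Big|u(t,x)-\Big(\frac{4\xi}{3\int\phi^4}\Big)^{1/2}\phi(x)\cos\omega t\Big|\le C\xi .
\]
\end{thm}

\begin{thm}\label{all}
Assume in addition that $\rho>0$ almost everywhere on $[0,1]$. Then almost surely, for Lebesgue almost every $\omega>\sqrt\mu$, equation \eqref{kg} has breathers of frequency $\omega$ with arbitrarily small amplitude.
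\end{thm}

In Theorem \ref{all} the spectrum of $H$ is $[\mu,\infty)$, so it contains $m^2\omega^2$ for every $m\ge1$.

\begin{rem}
Assumption (A2) holds for the standard choice $v=1_{[0,1]}$. It also holds for the $C^\infty$ function obtained by convolving all the functions $2^i1_{[0,2^{-i}]}$, $i\ge1$. Indeed, $|\hat v(\xi)|$ is then the product of the numbers $|\sin y_i|/y_i$ with $y_i=2^{-i-1}\xi$. The factors with $y_i\le1$ have a product bounded below. The other $O(\log\xi)$ factors are at least $\xi^{-4}$, except on a subset of $[2^l,2^{l+1}]$ of measure $O(l4^{-l})$.

Multiplying $v$ by a small constant preserves (A2), with a larger $\alpha$. Hence $V$ may be arbitrarily close to $\mu$ in any $C^r$ norm. For smooth $v$, the equation shows that the breathers are smooth and of Schwartz class in $x$.
\end{rem}

\subsection{Outline of the proof}

As in \cite{BCLS,M}, we expand in a Fourier series in time and regard $x$ as the evolution variable. A breather becomes an orbit homoclinic to zero. The idea we take from \cite{M} is that the reflections in the cells of the medium make every higher harmonic hyperbolic, so that a cubic equation for the first harmonic determines the orbit. Here the powers of a monodromy matrix become random products, and Floquet multipliers off the unit circle become positive Lyapunov exponents.

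These exponents tend to zero along the harmonics, so there is no spectral separation and no center manifold theorem applies. We use a Newton iteration in the spirit of Craig and Wayne \cite{CW} instead. Each step is truncated in frequency and in space, and needs three estimates.
\begin{itemize}
\item The truncated linearization is invertible for most frequencies, because its small eigenvalues move monotonically. Monotonicity is used in this way in \cite{BB}.
\item The spatial truncation causes a small error, because of hyperbolicity. We quantify this with the unitary representation of $SL_2(\R)$ used in \cite{F,SVW}.
\item The frequency truncation causes a small error, because for most frequencies a thin layer of harmonics below the cut-off is non-resonant. This follows from a weak $L^1$ bound for resolvents, a tool familiar from \cite{AENSS}.
\end{itemize}

Section \ref{sec2} sets up the spatial dynamics, and Section \ref{sec3} studies the maps across one cell. Section \ref{sec4} contains the spectral analysis. Theorem \ref{main} is proved in Section \ref{sec5} and Theorem \ref{all} in Section \ref{sec6}. Section \ref{sec7} discusses the limits of the method, and the appendix states the results that we quote.

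\section{Spatial dynamics formulation}\label{sec2}

Put $\lambda=\omega^2$ and rescale time so that the period is $2\pi$. Then \eqref{kg} becomes
\begin{equation}\label{F}
F(\lambda,u):=\lambda\partial_t^2u+Hu+f(u)=0 .
\end{equation}
All functions of $(t,x)$ below are real, even and $2\pi$-periodic in $t$. Thus $u=\sum_{m\in\Z}u_m(x)e^{imt}$ with real coefficients $u_m=u_{-m}$, and \eqref{F} is the system
\[
\partial_x^2u_m=(V-m^2\lambda)u_m+f(u)_m,\qquad m\in\Z .
\]
Its linearization at zero decouples into the equations
\begin{equation}\label{lin}
-\psi''+V\psi=z\psi,\qquad z=m^2\lambda .
\end{equation}

Fix $\beta\in(\alpha,1)$, and let $\jx=(1+x^2)^{1/2}$ and $w=\jx^{-1}$. We use the Banach spaces with norms
\[
\|u\|_X=\sum_m\|u_m\|_{H^1},\qquad \|u\|_Y=\sum_m\|u_m\|_{H^{-1}},\qquad
\|u\|_Z=\sum_me^{|m|^\beta}\|\jx u_m\|_{H^1}.
\]
The spaces $X$ and $Z$ are algebras, and $F(\lambda,\cdot)$ maps a small ball of $Z$ analytically into $Y$. We write $P_N$ for the projection onto $|m|\le N$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$, with normalized measure in $t$. The sets to which we apply Fubini's theorem are Borel sets or projections of Borel sets in Polish spaces, and so are measurable.

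\section{Time-one-maps}\label{sec3}

For $z>\mu$ let $k=\sqrt{z-\mu}$. Write a nonzero real solution of \eqref{lin} as $(\psi',k\psi)=re_\theta$, where $e_\theta=(\cos\theta,\sin\theta)$. Then
\begin{equation}\label{pr}
\theta'=k-\frac{V-\mu}{k}\sin^2\theta,\qquad(\log r)'=\frac{V-\mu}{k}\sin\theta\cos\theta .
\end{equation}
Let $T_s\in SL_2(\R)$ map $(\psi',k\psi)(0)$ to $(\psi',k\psi)(1)$ when $V=\mu+sv$ on $[0,1]$. The cell $[n,n+1]$ is crossed by $T_{q_n}$. On the circle of directions $\mathbb S=\R/\pi\Z$, the matrix $T_s$ acts by $\theta(0)\mapsto\Theta(s,\theta(0)):=\theta(1)$.

In this section $k\ge k_0>0$, and constants depend only on $k_0$, $v$ and $\rho$. By \eqref{pr}, $r$ changes by a bounded factor within a cell. For $s\in[0,1]$ we also have
\begin{equation}\label{mon}
\int_0^1v\sin^2\theta\,dx\ge c,\qquad
\frac ck\le-\partial_s\Theta=\frac1k\int_0^1\frac{r(x)^2}{r(1)^2}\,v\sin^2\theta\,dx\le\frac Ck .
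\end{equation}
The identity follows by differentiating \eqref{pr} in $s$. The first bound holds for large $k$ by the Riemann--Lebesgue lemma, since $\theta(x)=\theta(0)+kx+O(1/k)$. For bounded $k$ it holds by compactness, since the zeros of $\psi$ are isolated.

The role of the trace condition in \cite{M} is played by the bounded quantity
\[
\Delta(k)=k^{-1}|\hat v(2k)\sin2k| .
\]

\begin{lem}\label{inv}
Every probability measure $\nu$ on $\mathbb S$ satisfies $\E\|(T_{q_0})_*\nu-\nu\|_{TV}\ge c\Delta(k)^C$.
\end{lem}

\begin{proof}
Let $d$ be the left-hand side. For $j=1,2$ put
\[
c_j=\int e^{2ij\theta}d\nu,\qquad\Phi_j(s)=\int e^{2ij\Theta(s,\theta)}d\nu(\theta)-c_j .
\]
Then $\E|\Phi_j(q_0)|\le d$. Hence $|\Phi_1|+|\Phi_2|\le4d$ on a subset of $[0,1]$ of measure at least $1/(2\|\rho\|_\infty)$.

We have $e^{2i\Theta}=B(s)/\overline{B(\bar s)}$, where $B(s)=\psi'(1)+ik\psi(1)$ and $r(0)=1$. The function $B$ is entire, $|B|\le C$ for $|s|\le2$, and $|B|\ge c$ on $[0,1]$. So the $\Phi_j$ are holomorphic and uniformly bounded in a fixed neighborhood of $[0,1]$. Theorem \ref{small} gives $\vartheta>0$ with
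\[
|\Phi_1(0)|+|\Phi_2(0)|+|\Phi_1'(0)|\le Cd^\vartheta .
\]
At $s=0$ we have $\theta(x)=\theta(0)+kx$ and $r\equiv1$, so \eqref{mon} yields
\[
\Phi_j(0)=(e^{2ijk}-1)c_j,\qquad
\Phi_1'(0)=-\frac{ie^{2ik}}{2k}\Big(2\hat v(0)c_1-\overline{\hat v(2k)}\,c_2-\hat v(2k)\Big).
\]
The first formula gives $|c_j\sin2k|\le Cd^\vartheta$. The second then gives $\Delta(k)\le Cd^\vartheta$.
\end{proof}

\begin{lem}\label{mom}
With $\kappa(k)=c\Delta(k)^C$ for suitable constants, all $\theta$ and $n\ge1$ satisfy
\[
\E\,|T_{q_{n-1}}\cdots T_{q_0}e_\theta|^{-1}\le Ck\,e^{-\kappa(k)n}.
\]
The same bound holds when the cells are crossed from right to left.
\end{lem}

\begin{proof}
Since $\partial_\theta\Theta=|T_se_\theta|^{-2}$, the operator
\[
(\Pi_s\varphi)(\theta)=|T_se_\theta|^{-1}\varphi(\Theta(s,\theta))
\]
is unitary on $L^2(\mathbb S)$, and $T_s$ pushes $|\Pi_s\varphi|^2d\theta$ forward to $|\varphi|^2d\theta$. Let $A=\E\,\Pi_{q_0}$. The expectation in the lemma is $(A^n1)(\theta)$.

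Suppose $\Delta(k)>0$, since otherwise there is nothing to prove. Let $d\in(0,1]$ be the lower bound of Lemma \ref{inv}, with $c$ decreased if necessary, and let $M=\lceil8/d\rceil$. For a unit vector $\varphi_0$ put $\varphi_j=A^j\varphi_0$, $\nu_j=|\varphi_j|^2d\theta$ and $\eta=1-\|\varphi_M\|^2$. For $j<M$,
\[
\E\|\Pi_{q_0}\varphi_j-\varphi_{j+1}\|^2=\|\varphi_j\|^2-\|\varphi_{j+1}\|^2\le\eta,
\]
and therefore $\E\|(T_{q_0})_*\nu_{j+1}-\nu_j\|_{TV}\le2\sqrt\eta$. The measure $M^{-1}\sum_{j=1}^M\nu_j$ has mass at least $1-\eta$. Applying Lemma \ref{inv} to it gives
\[
d(1-\eta)\le2\sqrt\eta+2/M .
\]
Thus $\eta\ge d^2/64$. It follows that $\|A^M\|^2\le1-d^2/64$ and $\|A^n\|\le2e^{-cd^3n}$.

By \eqref{mon}, the random variable $\Theta(q_0,\theta)\in\mathbb S$ has a density bounded by $Ck$. Hence $(A^n1)(\theta)\le Ck\|A^{n-1}1\|_{L^1}$, which proves the bound. Reflection in $x$ replaces $v$ by $v(1-\cdot)$ and does not change $\Delta$.
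\end{proof}

By Jensen's inequality, the Lyapunov exponent at $z$ is at least $\kappa(k)$. As $\hat v$ is entire and not identically zero, the exponent is positive for all but countably many $z>\mu$.

\section{Spectral situation}\label{sec4}

\subsection{Hyperbolicity of the harmonics}

Let $k_m(\lambda)=\sqrt{m^2\lambda-\mu}$. For integers $j\ge1$ define the deterministic closed sets
\[
\mathcal D_j=\big\{\lambda\in[\mu+1/j,\mu+j]:\ \Delta(k_m(\lambda))\ge e^{-jm^\alpha}\text{ for all }m\ge1\big\}.
\]

\begin{lem}\label{full}
Almost every $\lambda>\mu$ belongs to some $\mathcal D_j$.
\end{lem}

\begin{proof}
Let $B$ be the set of $k>0$ with $|\hat v(2k)|<e^{-(2k)^\alpha}$ or $|\sin2k|<k^{-2}$. It has finite measure by (A2). On a compact interval $J\subset(\mu,\infty)$ both $k_m$ and $dk_m/d\lambda$ are comparable to $m$. Hence
\[
\sum_m|\{\lambda\in J:k_m(\lambda)\in B\}|\le C\sum_m\frac1m|B\cap[cm,Cm]|\le C|B| .
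\]
For almost every $\lambda$ we therefore have $k_m\notin B$ for all large $m$. Also $\Delta(k_m)\ne0$ for all $m$ outside a countable set of $\lambda$. These two properties imply $\lambda\in\mathcal D_j$ for large $j$.
\end{proof}

\begin{lem}\label{conf}
There are constants $b_j>0$ such that almost surely, for every $j$ and all sufficiently large integers $R$, there is a set $\mathcal B_{j,R}$ of measure at most $R^{-3}$ with the following property. Let $\lambda\in\mathcal D_j\setminus\mathcal B_{j,R}$ and $|m|^\alpha\le b_j\log R$. If $\psi$ solves \eqref{lin} on $[R,2R]$ and $\psi(2R)=0$, then
\[
|\psi'(2R)|\le e^{-R^{1/5}}\|\psi\|_{H^1(R,2R)} .
\]
The same holds for $[-2R,-R]$ and its left endpoint.
\end{lem}

\begin{proof}
For $m=0$, comparison gives $|\psi(2R-y)|\ge|\psi'(2R)|\mu^{-1/2}\sinh(\sqrt\mu\,y)$, which suffices.

Let $m\ge1$ and $\lambda\in\mathcal D_j$. If $b_j$ is small and $R$ is large, then $\kappa(k_m)\ge R^{-1/2}$. By Lemma \ref{mom} and Markov's inequality, the event $r(R)<e^{R^{1/4}}r(2R)$ has probability at most $C_jm\exp(R^{1/4}-R^{1/2})$. Let $\mathcal B_{j,R}$ be the set of $\lambda\in\mathcal D_j$ for which this event, or its analogue on the left, occurs for one of the permitted $m$. Then $\sum_RR^3\,\E|\mathcal B_{j,R}|<\infty$, so almost surely $|\mathcal B_{j,R}|\le R^{-3}$ for large $R$. It remains to note that $r(2R)=|\psi'(2R)|$ and $r(R)\le C_jm\|\psi\|_{H^1(R,R+1)}$.
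\end{proof}

\subsection{Non-resonance of the eigenvalues}

Call $z>\mu$ \emph{regular} if there are $\gamma>0$ and solutions $\psi_\pm$ of \eqref{lin} such that, as $x\to\pm\infty$, the quantity $|x|^{-1}\log r(x)$ tends to $-\gamma$ for $\psi_\pm$ and to $\gamma$ for every solution independent of $\psi_\pm$. By Section \ref{sec3} and Theorem \ref{osc}, each $z>\mu$ outside a countable set is almost surely regular.

To pass from almost every energy to every eigenvalue we use a form of Kotani's averaging argument \cite{KS}. For non-resonance we compare the velocities of two eigenvalues, as is done on the lattice in \cite{LW}. Write $v_n=v(\cdot-n)$.

\begin{lem}\label{fam}
Fix $V$, let $\chi$ be a nonempty finite sum of functions $v_n$, and put $H_s=H+s\chi$.
\begin{itemize}
\item[i)] The set of pairs $(s,E)$ for which $E$ is an eigenvalue of $H_s$ is a countable union of graphs of bi-Lipschitz maps between subsets of $\R$.
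\item[ii)] Let $m\ge2$. There are only countably many $s$ for which $H_s$ has eigenvalues $E$ and $m^2E$ whose real normalized eigenfunctions $\phi,\psi$ satisfy $m^2\int\chi\phi^2\ne\int\chi\psi^2$.
\end{itemize}
\end{lem}

\begin{proof}
If $H_s\phi=E\phi$ and $H_{\tilde s}\tilde\phi=\tilde E\tilde\phi$, then
\begin{equation}\label{fh}
(\tilde E-E)\langle\phi,\tilde\phi\rangle=(\tilde s-s)\langle\chi\phi,\tilde\phi\rangle .
\end{equation}
Eigenfunctions have isolated zeros, so $\int\chi\phi^2>0$. Since $L^2$ is separable, the real normalized eigenfunctions are covered by countably many balls, on each of which both inner products in \eqref{fh} lie between two positive constants. This proves i).

If ii) fails, separability gives such a pair $(\phi,\psi)$, with parameter $s$, which is a limit of such pairs $(\tilde\phi,\tilde\psi)$ with parameters $\tilde s\ne s$. By \eqref{fh},
\[
m^2\frac{\langle\chi\phi,\tilde\phi\rangle}{\langle\phi,\tilde\phi\rangle}
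=\frac{m^2(\tilde E-E)}{\tilde s-s}
=\frac{\langle\chi\psi,\tilde\psi\rangle}{\langle\psi,\tilde\psi\rangle}.
\]
In the limit $m^2\int\chi\phi^2=\int\chi\psi^2$, a contradiction.
\end{proof}

\begin{prop}\label{eig}
Almost surely, every eigenvalue $E$ of $H$ has the following properties.
\begin{itemize}
\item[i)] $E$ is a Lebesgue density point of some $\mathcal D_j$.
\item[ii)] $m^2E$ is regular for all $m\ge1$.
\item[iii)] $m^2E$ is not an eigenvalue for any $m\ge2$.
\end{itemize}
\end{prop}

\begin{proof}
For regular $z$ let $Q(z)=(\int v_n\psi_+^2)_{n=1}^5\in\R^5$. We consider the auxiliary property
\begin{itemize}
\item[iv)] $Q(E)$ and $Q(m^2E)$ are linearly independent for all $m\ge2$.
\end{itemize}
We claim that for fixed $E>\mu$ outside a countable set, iv) holds almost surely. Fix $m$ and condition on $(q_n)_{n\ge6}$. This fixes the data of both decaying solutions at $x=6$, and the $2\times2$ minors of the two vectors become analytic functions of $q_1,\dots,q_5$. At $q_1=\dots=q_5=0$, the vector $Q(E)$ is a nonzero multiple of
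\[
\big(2\hat v(0)-be^{2ik_1n}-\bar be^{-2ik_1n}\big)_{n=1}^5,\qquad|b|=|\hat v(2k_1)|,
\]
where $k_1=k_1(E)$. The vector $Q(m^2E)$ has the same form with $k_m(E)$. Outside a countable set of $E$ we have $b\ne0$, and the five numbers $1$, $e^{\pm2ik_1}$, $e^{\pm2ik_m}$ are distinct. The vectors are then independent by Vandermonde's determinant. So some minor is not identically zero, which proves the claim.

Let $\mathcal N$ be the set of $E>\mu$ for which i), ii) or iv) fails. It does not depend on $q_0$. By Lemma \ref{full} and Fubini's theorem it is almost surely a null set. By Lemma \ref{fam} i) with $\chi=v_0$, for almost every $q_0$ it contains no eigenvalue. Hence almost surely all eigenvalues satisfy i), ii) and iv).

Suppose that $E$ and $m^2E$ are both eigenvalues. Their eigenfunctions $\phi,\psi$ are multiples of the respective solutions $\psi_+$. By iv), $m^2\int v_n\phi^2\ne\int v_n\psi^2$ for some $n\in\{1,\dots,5\}$. This event has probability zero by Lemma \ref{fam} ii) with $\chi=v_n$ and Fubini's theorem.
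\end{proof}

\subsection{Resolvents on bounded intervals}

Let $H_\Lambda$ be the Dirichlet restriction of $H$ to $\Lambda=(-R,R)$, $R\ge1$. The next estimate is deterministic and uniform in $R$.

\begin{lem}\label{weak}
Let $I$ be an interval contained in a fixed compact subset of $(0,\infty)$. For all large $m$ and all $y>0$,
\[
\big|\{\lambda\in I:\|w(H_\Lambda-m^2\lambda)^{-1}w\|>1+y\}\big|\le\frac Cy\Big(\frac1{m^2}+\frac{|I|}m\Big).
\]
\end{lem}

\begin{proof}
Let $z_i,\varphi_i$ be the eigenvalues and normalized eigenfunctions of $H_\Lambda$. For $k\ge1$, let $G$ and $G_0$ be the resolvents of $H_\Lambda$ and of the Dirichlet operator $-\partial_x^2$ at $k^2+ik$. We have $G=(1-GV)G_0$ and $\|GV\|\le C$. With $\xi_l=\pi l/(2R)$ it follows that
\[
\sum_i\frac{\varphi_i(x)^2}{|z_i-k^2-ik|^2}=\|G\delta_x\|^2\le C\|G_0\delta_x\|^2
\le\frac C{Rk^2}\sum_{l\ge1}\frac1{\max(1,|\xi_l-k|^2)}\le\frac C{k^2}.
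\]
Therefore $\sum_{|z_i-k^2|\le k}\|w\varphi_i\|^2\le C$.

The set $J=\{z:\dist(z,m^2I)\le1\}$ is covered by $C(1+m|I|)$ such windows. The eigenvalues outside $J$ contribute an operator of norm at most $1$. The others contribute
\[
\sum_{z_i\in J}\frac{w\varphi_i\otimes w\varphi_i}{z_i-m^2\lambda}.
\]
Apply Theorem \ref{hil} to this sum in the Hilbert--Schmidt norm, and change variables from $m^2\lambda$ to $\lambda$.
\end{proof}

\section{Construction of the homoclinic orbit}\label{sec5}

Fix a potential for which Lemma \ref{conf} and Proposition \ref{eig} hold. Fix an eigenvalue $E$ with eigenfunction $\phi$, and an index $j$ as in Proposition \ref{eig} i). For small $\eps>0$ we consider
\[
\lambda=E+\sigma a^2,\qquad\eps\le a\le\sqrt2\,\eps .
\]
These $\lambda$ form an interval $I$ with $|I|=\eps^2$, and $|I\setminus\mathcal D_j|=o(\eps^2)$. Constants may depend on the potential and on $E$, but not on $\eps$ or on the step $n$ of the iteration.

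\subsection{The approximate orbit}

Let
\[
\mathcal L=E\partial_t^2+H,\qquad U=\Big(\frac4{3\int\phi^4}\Big)^{1/2}\phi(x)\cos t .
\]
By Proposition \ref{eig} iii) and $H\ge\mu$, the kernel of $\mathcal L$ in $L^2$ is spanned by $U$. The amplitude is chosen so that $\langle U^3,U\rangle=\|U\|^2$, that is,
\begin{equation}\label{twist}
\langle\partial_t^2U+U^3,U\rangle=0,\qquad\langle\partial_t^2U+3U^3,U\rangle=2\|U\|^2 .
\end{equation}
Call a trigonometric polynomial in $t$ \emph{admissible} if its coefficients are $O(e^{-c|x|})$ for some $c>0$.

\begin{lem}\label{solve}
If $g$ is admissible and $\langle g,U\rangle=0$, then $\mathcal Lh=g$ has a solution for which $h$, $\partial_xh$ and $\partial_x^2h$ are admissible.
\end{lem}

\begin{proof}
For $m=0$, the kernel of $H^{-1}$ is bounded by $Ce^{-\sqrt\mu|x-y|}$. For $m\ge2$, the solutions $\psi_\pm$ at $m^2E$ are independent. Normalize $\psi_+\psi_-'-\psi_+'\psi_-=1$ and put
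\[
h_m=\psi_+\int_{-\infty}^x\psi_-g_m+\psi_-\int_x^\infty\psi_+g_m .
\]
For $m=1$ take a second solution $\tilde\phi$ with $\phi\tilde\phi'-\phi'\tilde\phi=1$ and put
\[
h_1=\phi\int_0^x\tilde\phi g_1+\tilde\phi\int_x^\infty\phi g_1 .
\]
Here $\int_x^\infty\phi g_1=-\int_{-\infty}^x\phi g_1$. At each end, regularity bounds the decaying solution and its derivative by $C_\delta e^{-(\gamma-\delta)|x|}$, and the growing one by $C_\delta e^{(\gamma+\delta)|x|}$. For small $\delta$ this gives exponential decay of $h_m$ and $h_m'$, and the equation gives it for $h_m''$.
\end{proof}

Insert $u_*=a\sum_{i=0}^Ka^iU^{(i)}$ with $U^{(0)}=U$ into \eqref{F}. Comparing powers of $a$ gives $\mathcal LU^{(1)}=0$, $\mathcal LU^{(2)}=-\sigma(\partial_t^2U+U^3)$ and
\[
\mathcal LU^{(i+2)}=-\sigma\big(\partial_t^2U^{(i)}+3U^2U^{(i)}\big)+g^{(i)},\qquad i\ge1,
\]
where $g^{(i)}$ is a polynomial in $U^{(0)},\dots,U^{(i-1)}$. The equation for $U^{(2)}$ is solvable by \eqref{twist} and Lemma \ref{solve}. By the second identity in \eqref{twist}, the equation for $U^{(i+2)}$ becomes solvable after a multiple of $U$ is added to $U^{(i)}$. This does not affect the earlier equations. For every $K$ we thus obtain $u_*$ with
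\begin{equation}\label{start}
\|F(\lambda,u_*)\|_Y\le C\eps^{K+2},\qquad\Big\|\frac d{d\lambda}F(\lambda,u_*)\Big\|_Y\le C\eps^K .
\end{equation}

\subsection{Choice of the scales}

Let $b=(1-\beta)/2$ and fix an integer $p\ge3$ with $p\alpha/\beta\le p-2$. Fix $n_0\ge2$ so large that for $n\ge n_0$
\begin{equation}\label{n0}
\begin{gathered}
(n+3)^p\ge(n+2)^p+31(n+1)^{p-2}+1,\qquad2(n+2)^p\ge(n+4)^p+1,\\
n^{p-1+b}\ge(n+4)^p-n^p+31(n+1)^{p-2}+1 .
\end{gathered}
\end{equation}
Take $K=(n_0+3)^p$ in \eqref{start}. With $\tau=\log(1/\eps)$ define
\[
N_n=(\tau n^p)^{1/\beta},\qquad\ell_n=(\tau n^{p-1+b})^{1/\beta},\qquad
R_n=2\lceil\eps^{-n^{p-2}}\rceil,\qquad\delta_n=e^{-\ell_n^\beta}=\eps^{n^{p-1+b}}.
\]
Note that $e^{-N_n^\beta}=\eps^{n^p}$ and $(1-b)/\beta>1$. For small $\eps$ and all $n\ge n_0$,
\begin{equation}\label{sc}
\begin{gathered}
1\le\ell_n\le N_n,\qquad N_n+2\ell_n\le N_{n+1},\qquad\sum_n\ell_n/N_n\le C,\\
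\tau\le N_n\le R_n,\qquad2R_n\le R_{n+1},\qquad N_n^\alpha\le b_j\log(R_n/2).
\end{gathered}
\end{equation}
Let $X_n$ consist of the $u\in X$ that are supported in $|x|\le R_n$ and satisfy $P_{N_n}u=u$. Let $Y_n$ consist of the $g\in Y$ that are supported in $|x|\le R_n$ and satisfy $P_{N_n+\ell_n}g=g$.

Fix a smooth cut-off $\zeta$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The iteration starts from $u^{n_0}=\zeta(x/R_{n_0})u_*\in X_{n_0}$. It differs from $u_*$ by $O(e^{-c/\eps})$ in $Z$, together with its $\lambda$-derivative. All iterates will be maps $u:I\to X_n$ with
\begin{equation}\label{ap}
\|u-aU\|_Z\le C_0\eps^2,\qquad\Lip_X(\jx u)\le C_0\eps^{-1},
\end{equation}
where $\Lip$ is the Lipschitz constant in $\lambda$. We fix $C_0\ge2$ so that $u^{n_0}$ satisfies \eqref{ap} with $C_0/2$.

\subsection{Analysis of the linearized system}

Let $n\ge n_0$ and let $u:I\to X_n$ satisfy \eqref{ap}. The function $W=f'(u)$ is supported in $|x|\le R_n$. Every term of its power series contains at least two factors $u$. Hence $W=3\sigma a^2U^2+O(\eps^3)$ uniformly, and
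\begin{equation}\label{W}
\sum_me^{|m|^\beta}\|w^{-2}W_m\|_\infty\le C\eps^2,\qquad
\sum_m\|w^{-2}(W_m(\lambda)-W_m(\tilde\lambda))\|_\infty\le C|\lambda-\tilde\lambda| .
\end{equation}
In this subsection we write $N=N_{n+1}$, $R=R_{n+1}$ and $\Lambda=(-R,R)$. Let
\[
L=\lambda\partial_t^2+H+W,\qquad\hat L=P_N(\lambda\partial_t^2+H_\Lambda+W)P_N .
\]
We regard $\hat L$ as a self-adjoint operator on the range of $P_N$ in $L^2$. It is bounded below and has compact resolvent.

\begin{lem}\label{cross}
For small $\eps$, the set of $\lambda\in I$ for which $\hat L$ has an eigenvalue in $(-R^{-6},R^{-6})$ has measure at most $CR^{-3}$.
\end{lem}

\begin{proof}
Let $\vartheta>0$. We first show that for small $\eps$, independently of $n$, $u$ and $\lambda$, every normalized eigenfunction $h$ of $\hat L$ with eigenvalue $|e|\le\eps^3$ satisfies
\begin{equation}\label{far}
\|\partial_th\|^2\ge\tfrac34,\qquad\|wh\|\le\vartheta\|\partial_th\| .
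\end{equation}
The equation for $h_0$ and $H_\Lambda\ge\mu$ give $\|h_0\|\le C\eps^2$, which proves the first bound.

Suppose that the second bound fails along a sequence $\eps\to0$. Then $\|\partial_th\|\le1/\vartheta$ and $\|wh\|\ge\vartheta/2$. The equation gives $\|\partial_xh\|^2\le\lambda\|\partial_th\|^2+C$. So, after extension by zero, a subsequence converges weakly in $H^1$ to some $h_\infty$. By Rellich's theorem and the decay of $w$, we have $wh\to wh_\infty$ in $L^2$, and thus $h_\infty\ne0$. Since $N,R\to\infty$ and $W\to0$, we get $\mathcal Lh_\infty=0$. Hence $h_\infty=cU$ with $c\ne0$.

Now test $\hat Lh=eh$ with $\zeta(x/R)U$ and divide by $\sigma a^2$. Both $e$ and $\mathcal L(\zeta(x/R)U)$ are $o(\eps^2)$. In the limit,
\[
0=\langle h_\infty,\partial_t^2U+3U^3\rangle=2c\|U\|^2 .
\]
This contradiction proves \eqref{far}.

Let $e_1(\lambda)\le e_2(\lambda)\le\dots$ be the eigenvalues of $\hat L$. They are Lipschitz functions, because $\hat L(\tilde\lambda)-\hat L(\lambda)$ is bounded with norm at most $CN^2|\tilde\lambda-\lambda|$. Suppose $|e_i(\lambda)|\le\eps^3$ and $\tilde\lambda>\lambda$. For a normalized $h$ in the corresponding eigenspace, \eqref{W} and \eqref{far} with small $\vartheta$ give
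\[
\langle(\hat L(\tilde\lambda)-\hat L(\lambda))h,h\rangle
\le(\tilde\lambda-\lambda)\big(-\|\partial_th\|^2+C\|wh\|^2\big)\le-\tfrac12(\tilde\lambda-\lambda).
\]
By first order perturbation theory, the upper right Dini derivative of $e_i$ is at most $-\frac12$ wherever $|e_i|\le\eps^3$. So $e_i$ cannot cross a level in $[-\eps^3,\eps^3]$ upwards, and $\{|e_i|<R^{-6}\}$ is an interval of length at most $4R^{-6}$.

Finally, $\hat L\ge-\partial_x^2-CN^2$. By the min-max principle this interval is empty for $i>CN^2R$. The lemma follows from $N\le R$.
\end{proof}

Let $\mathcal R_n\subset I$ be the union of three sets: the set in Lemma \ref{cross}, the set $I\cap\mathcal B_{j,R/2}$, and the set of $\lambda$ for which
\[
\|w(H_\Lambda-m^2\lambda)^{-1}w\|>1+\eps^{-2}\tau^{-1/2}\quad\text{for some integer }m\in(N-\ell_n,N].
\]
The layers $(N_{n+1}-\ell_n,N_{n+1}]$ are disjoint and lie above $\tau$. Lemmas \ref{conf}, \ref{weak} and \ref{cross} therefore give, for any sequence of iterates satisfying \eqref{ap},
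\begin{equation}\label{meas}
\sum_n|\mathcal R_n|\le C\eps^3+C\eps^2\tau^{1/2}\Big(\sum_{m\ge\tau}\frac1{m^2}+\eps^2\sum_n\frac{\ell_n}{N_n}\Big)=o(\eps^2).
\end{equation}

\begin{lem}\label{approx}
Let $\eps$ be small and $M_n=R_{n+1}^{30}$. For $\lambda\in(I\cap\mathcal D_j)\setminus\mathcal R_n$ there is a linear map $S:Y_n\to X_{n+1}$ such that $S$ and $\mathcal E=LS-\mathrm{id}:Y_n\to Y$ satisfy, on this set of $\lambda$,
\[
\|S\|\le M_n,\qquad\Lip S\le M_n,\qquad\|\mathcal E\|\le\delta_nM_n,\qquad\Lip\mathcal E\le M_n .
\]
\end{lem}

\begin{proof}
Let $Sg$ be $\hat L^{-1}P_Ng|_\Lambda$, extended by zero. This is defined for all $g\in Y$. Write $\hat L=D+B$ with the Dirichlet operator $D=1-\partial_x^2$ and $\|B\|\le CN^2$. Then
\[
\hat L^{-1}=D^{-1}-D^{-1}BD^{-1}+D^{-1}B\hat L^{-1}BD^{-1},\qquad\|\hat L^{-1}\|_{L^2\to L^2}\le R^6 .
\]
Passing from $\ell^2$ to $\ell^1$ in $m$ costs a factor $CN^{1/2}$, so $\|S\|_{Y\to X}\le CR^{11}$. As a map from $X_{n+1}$ to $Y$, the operator $L$ has norm and Lipschitz constant at most $CN^2$. The resolvent identity gives $\Lip S\le CR^{24}$, and hence $\Lip\mathcal E\le CR^{26}$.

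It remains to bound $\mathcal E$. Let $g\in Y_n$ and $h=Sg$. On $R/2<|x|<R$ both $g$ and $W$ vanish, so each $h_m$ solves \eqref{lin} there. With one-sided derivatives and Dirac masses at $\pm R$,
\begin{equation}\label{leak}
\mathcal Eg=\sum_{|m|\le N}\big(h_m'(R)\,\delta_{x=R}-h_m'(-R)\,\delta_{x=-R}\big)e^{imt}+(1-P_N)(Wh).
\end{equation}
By Lemma \ref{conf} and \eqref{sc}, the sum has $Y$-norm at most $Ce^{-(R/2)^{1/5}}\|h\|_X\le\delta_n\|h\|_X$.

For the last term put
\[
\Omega(m)=\exp\big((|m|-N+\ell_n)_+^\beta\big),\qquad\Sigma=\sum_m\Omega(m)\|wh_m\| .
\]
Since $\Omega(m)\le e^{|m-m'|^\beta}\Omega(m')$, the first bound in \eqref{W} yields
\begin{equation}\label{Om}
\sum_m\Omega(m)\|w^{-1}(Wh)_m\|\le C\eps^2\Sigma .
\end{equation}
For $|m|\le N-\ell_n$ we have $\Omega(m)=1$. For $N-\ell_n<|m|\le N$ we have $g_m=0$ by \eqref{sc}, so
\[
h_m=-(H_\Lambda-m^2\lambda)^{-1}(Wh)_m .
\]
As $\lambda\notin\mathcal R_n$, it follows that
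\[
\Sigma\le\|h\|_X+C(1+\eps^{-2}\tau^{-1/2})\eps^2\Sigma .
\]
Hence $\Sigma\le2\|h\|_X$ for small $\eps$. For $|m|>N$ we have $\Omega(m)\ge\delta_n^{-1}$. So \eqref{Om} bounds the last term of \eqref{leak} by $\delta_n\|h\|_X$. Altogether $\|\mathcal E\|\le2\delta_n\|S\|\le\delta_nM_n$.
\end{proof}

\subsection{Persistence of the approximate orbit}

For a map $y$ from a subset of $I$ into a Banach space $B$, put
\[
[y]_{B,n}=\sup\|y\|_B+\eps^{n^p}\Lip_By .
\]
These norms decrease with $n$, and they are submultiplicative under bounded bilinear maps.

\begin{prop}\label{iter}
For small $\eps$ and all $n\ge n_0$ there are maps $u^n:I\to X_n$ satisfying \eqref{ap}, and sets $\mathcal A_{n_0}=I\cap\mathcal D_j$, $\mathcal A_{n+1}=\mathcal A_n\setminus\mathcal R_n$, such that
\begin{itemize}
\item[a)] for $n>n_0$, the correction $h^n=u^n-u^{n-1}$ satisfies $[h^n]_{X,n}\le\eps^{(n+1)^p}$ on $I$;
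\item[b)] $[F(\lambda,u^n)]_{Y,n}\le\eps^{(n+3)^p}$ on $\mathcal A_n$.
\end{itemize}
\end{prop}

\begin{proof}
For $n=n_0$, property b) follows from \eqref{start}. Whenever a) holds for $h^n\in X_n$, we have
\begin{equation}\label{sum}
[h^n]_{Z,n}+\Lip_X(\jx h^n)\le CR_n\eps^{(n+1)^p-n^p}\le\eps^{n^{p-1}}.
\end{equation}
The right-hand sides sum to at most $\eps^2$ over $n>n_0$. So a), up to step $n$, implies \eqref{ap} for $u^n$ and also $[u^n]_{Z,n}\le C\eps$.

Assume that step $n$ is complete, and apply Lemma \ref{approx} with $u=u^n$. On $\mathcal A_{n+1}$ define
\[
g=P_{N_n+\ell_n}F(\lambda,u^n)\in Y_n,\qquad h^{n+1}=-Sg .
\]
We have $M_n\le\eps^{-31(n+1)^{p-2}}$. By b) and \eqref{n0},
\[
[h^{n+1}]_{X,n+1}\le2M_n\eps^{(n+3)^p}\le\eps^{(n+2)^p}.
\]
Extend $h^{n+1}$ to $I$ by continuity to the closure of $\mathcal A_{n+1}$, linearly across the gaps, and by constants at the ends. This increases neither the supremum nor the Lipschitz constant, so a) holds at step $n+1$.

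On $\mathcal A_{n+1}$ the new residual is
\begin{equation}\label{res}
F(\lambda,u^{n+1})=(1-P_{N_n+\ell_n})f(u^n)-\mathcal Eg+\big(f(u^n+h^{n+1})-f(u^n)-f'(u^n)h^{n+1}\big).
\end{equation}
To estimate the first term, let $|m_i|\le N_n$ and $\sum_i|m_i|\ge N_n+\ell_n$. Then
\[
\sum_i|m_i|^\beta\ge N_n^\beta+\ell_n^\beta .
\]
Indeed, we may decrease the $|m_i|$ to real numbers with sum exactly $N_n+\ell_n$. A concave function on this polytope is minimal at a vertex, and the vertices are the permutations of $(N_n,\ell_n,0,\dots,0)$. We apply this to each term of the power series of $f(u^n)$ and use $[u^n]_{Z,n}\le C\eps$. The first term of \eqref{res} then has norm $[\cdot]_{Y,n+1}$ at most $\eps^{n^p}\delta_n$.

By Lemma \ref{approx} and $\eps^{(n+1)^p}\le\delta_n$, the second term has norm at most $2\delta_nM_n\eps^{(n+3)^p}$. The third has norm at most $C\eps^{2(n+2)^p}$. By \eqref{n0} the sum of the three is at most $C\eps^{(n+4)^p+1}$. This proves b) at step $n+1$.
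\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{meas}, the set $\mathcal A=\bigcap_n\mathcal A_n$ has measure $(1-o(1))|I|$. Let $\lambda\in\mathcal A$. By \eqref{sum}, $u^n$ converges in $Z$ to some $u$. Property b) gives $F(\lambda,u)=0$, and \eqref{ap} gives $\|u-aU\|_Z\le C_0\eps^2$. In particular $u_1\ne0$, so the minimal period is $2\pi$.

For each $l$ the series $\sum_nN_n^lR_n^l\eps^{(n+1)^p}$ converges. By a), therefore,
\begin{equation}\label{dec}
\sum_m(1+|m|)^l\|\jx^lu_m\|_{H^1}<\infty\qquad\text{for all }l .
\end{equation}
So $u$ and its time derivatives decay faster than every power of $x$. The equation gives the same for $\partial_x^2u$, and interpolation gives it for $\partial_xu$. Thus $u(\omega t,x)$ is a breather. We let $\mathcal C$ consist of the numbers $\xi=|\lambda-E|$ obtained in this way for $\eps^2=2^{-i}$ and all large $i$.
\end{proof}

\section{Breathers for almost every frequency}\label{sec6}

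We now prove Theorem \ref{all}. Fix a small $\delta>0$. Let $\mathcal G$ be the set of pairs $(q,\lambda)$, $q=(q_n)$, for which \eqref{F} has a solution with \eqref{dec}, $u_1\ne0$ and $\sup|u|<\delta$. Condition \eqref{dec} defines a separable Fr\'echet space, so $\mathcal G$ is measurable. It is invariant under the shift of $q$. By ergodicity, for each $\lambda$ the event $(q,\lambda)\in\mathcal G$ has probability $0$ or $1$.

Let $\mathcal Z$ be the set of $\lambda>\mu$ for which this probability is $0$. It suffices to show $|\mathcal Z|=0$, because we may then apply Fubini's theorem along a sequence $\delta\to0$. Almost surely, $(q,\lambda)\notin\mathcal G$ for almost every $\lambda\in\mathcal Z$. By Theorem \ref{main}, therefore,
\begin{equation}\label{nod}
\text{almost surely no eigenvalue of $H$ is a density point of $\mathcal Z$.}
\end{equation}

Suppose $|\mathcal Z|>0$, and take a compact set $\mathcal Z'\subset(\mu,\infty)$ of positive measure consisting of density points of $\mathcal Z$. For $z\in\mathcal Z'$ and an integer $l\ge1$, equation \eqref{pr} gives
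\[
\theta(l)-\theta(0)=kl-\frac1k\sum_{n=0}^{l-1}q_n\int v_n\sin^2\theta\,dx .
\]
If $q_0,\dots,q_{l-1}\le\eta$, this is at least $kl-\eta l\|v\|_{L^1}/k$. If $q_0,\dots,q_{l-1}\ge\frac12$, it is at most $kl-cl/(2k)$ by \eqref{mon}. Choose $\eta\in(0,\frac12)$ small and then $l$ large, so that the first bound exceeds the second by more than $\pi$ for all $z\in\mathcal Z'$. Put $\chi=v_0+\dots+v_{l-1}$.

Consider $q$ with $q_0,\dots,q_{l-1}\le\eta$. For almost every such $q$, almost every $z\in\mathcal Z'$ is regular. Continue the solution $\psi_-$ from $(-\infty,0]$ to $x=l$ with the potential $V+s\chi$. As $s$ runs through $[0,\frac12]$, its angle at $l$ drops by more than $\pi$. For some $s$ it therefore matches the direction of $\psi_+$, and $z$ is an eigenvalue of $H+s\chi$. By Lemma \ref{fam} i), the set of $s\in[0,\frac12]$ for which $H+s\chi$ has an eigenvalue in $\mathcal Z'$ is not a null set.

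Since $\rho>0$ almost everywhere, Fubini's theorem shows that $H$ has an eigenvalue in $\mathcal Z'$ with positive probability. This contradicts \eqref{nod} and proves Theorem \ref{all}. \qed

\section{Discussion}\label{sec7}

The periodic constructions need an exact relation between the frequency and the medium, because one harmonic inside a band can carry energy to infinity. Disorder reflects all harmonics at almost every frequency, including the even ones. This is why neither a tuning of the coefficients nor an odd nonlinearity is needed here.

The reflections become weak at high frequency. Accordingly, we prove spatial decay faster than every power, but not exponential decay. Assumption (A2) ensures that the localization length grows more slowly than the harmonics of the solution decay, and we do not know whether it can be dropped. The proof also uses the density of the couplings, so it does not cover Bernoulli variables. Quadratic terms in $f$, solutions with several frequencies, and the stability of the breathers are not treated.

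\appendix

\section{Results from the literature}

\begin{thm}[{\cite[Theorem 1.1]{DSS}}]\label{loc}
Let $v\in L^1$ be real, nonzero and supported in $[0,1]$. Let the $q_n$ be independent, identically distributed, bounded and not constant. Then $H$ almost surely has pure point spectrum with exponentially decaying eigenfunctions.
\end{thm}

\begin{thm}[Oseledets, see \cite{Ru}]\label{osc}
Let $A_n$ be the product of the first $n$ terms of a bounded sequence of independent, identically distributed matrices in $SL_2(\R)$. Suppose $\gamma=\lim n^{-1}\E\log\|A_n\|>0$. Then almost surely there is a line such that $n^{-1}\log|A_ne|\to-\gamma$ for nonzero $e$ on this line, and $n^{-1}\log|A_ne|\to\gamma$ for all $e$ off it.
\end{thm}

\begin{thm}\label{small}
Let $\delta,s_0>0$. There are $C,\vartheta>0$ with the following property. If $\Phi$ is holomorphic and bounded by $1$ on $(-\delta,1+\delta)+i(-\delta,\delta)$, and $|\Phi|\le d$ on a subset of $[0,1]$ of measure at least $s_0$, then $|\Phi(0)|+|\Phi'(0)|\le Cd^\vartheta$.
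\end{thm}

This is a standard consequence of the two-constants theorem \cite[Section 4.3]{Ra}. In the upper half of the rectangle, the subset has harmonic measure at least $cs_0$ at all points of a fixed disc. The three circles theorem carries the resulting bound to a neighborhood of $0$.

\begin{thm}\label{hil}
There is an absolute constant $C$ such that for finitely many vectors $B_i$ in a Hilbert space, real numbers $z_i$, and $y>0$,
\[
\Big|\Big\{z\in\R:\Big\|\sum_i\frac{B_i}{z_i-z}\Big\|>y\Big\}\Big|\le\frac Cy\sum_i\|B_i\| .
\]
\end{thm}

This is the weak type $(1,1)$ inequality for the Hilbert transform with values in a Hilbert space \cite[Chapter II, \S5]{St}, applied to approximations of point masses.

\end{document}
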